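# Sobolev homeomorphisms with prescribed measurable Jacobian

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a measurable function of mean one on a bounded Lipschitz domain in $\mathbb R^n$, bounded away from $0$ and $\infty$. We prove that $f$ is the Jacobian of a homeomorphism that fixes the boundary and belongs, with its inverse, to $W^{1,p}$ for every $p<\infty$. The conclusion is known to fail for $p=\infty$. We also treat unbounded densities and characterize the Jacobians of such homeomorphisms.

## 1. Introduction

Let $n\ge2$ and let $\Omega\subset\mathbb R^n$ be a bounded connected Lipschitz domain. For $f>0$ with $\int_\Omega f=|\Omega|$, consider
$$\det Du=f\ \text{ a.e. in }\Omega,\qquad u=\mathrm{id}\ \text{ on }\partial\Omega. \tag{1}$$

### Previous results

For smooth, Hölder or sufficiently regular Sobolev data on regular domains, (1) was solved by Moser [Mo], Dacorogna–Moser [DM] and Ye [Y]. For rough data the following is known.

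- Rivière and Ye [RY] found Hölder continuous solutions, in the sense of the change of variables formula, for data in $L^\infty$ or BMO that are bounded below.
- Burago–Kleiner [BK] and McMullen [Mc] found densities, bounded above and below, that are not Jacobians of bi-Lipschitz maps.
- On convex domains, optimal transport gives a $W^{1,1+\epsilon}$ solution for densities bounded above and below, but without the boundary condition [DFS, Sc, SY]. This map is locally in $W^{1,p}$ if $f$ is continuous or sufficiently close to a constant [C]. For each $p>1$, the underlying Monge–Ampère estimate fails when $\sup f/\inf f$ is large [W].
- For $q<n$ there are pointwise solutions in $W^{1,q}$ [KRW]. They need not be injective or satisfy the change of variables formula.
- A generic $f\in L^p$ that is bounded below admits no solution of (1) in $W^{1,np}$ [GKL].
- Suragan [Su] recently constructed a continuous, sign-changing function that is not the Jacobian of any $W^{1,n}_{\rm loc}$ map. This disproves Iwaniec's conjecture.

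Fischer and Kneuss [FK] solved the planar *inequality* $\det Du\ge f$. For the equation they record as open, for every $p\le\infty$, whether data in $L^p$ admit a weak solution of (1) in any space $W^{1,q}$ with $q\geq1$.

### New results

**Theorem 1.** There is $C=C(\Omega)$ with the following property. If $K\ge2$, $K^{-1}\le f\le K$ and $\int_\Omega f=|\Omega|$, then (1) is solved by a homeomorphism $u$ of $\overline\Omega$ such that, for all $2\le p<\infty$, both $u$ and $u^{-1}$ lie in $W^{1,p}(\Omega)$ and
$$\|Du\|_{L^p(\Omega)}+\|Du^{-1}\|_{L^p(\Omega)}\le K^C\exp(C\log^2p). \tag{2}$$

In particular, $u$ is bi-Hölder with every exponent below one.

**Theorem 2.** There is $\gamma=\gamma(\Omega)>0$ with the following property. If $f>0$, $\int_\Omega f=|\Omega|$, and $f+1/f\in L^r(\Omega)$ with $n/\gamma<r<\infty$, then (1) is solved by a homeomorphism $u$ of $\overline\Omega$ with $u,u^{-1}\in W^{1,\gamma r}(\Omega)$. One map $u$ works for all such $r$.

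**Corollary 3.** Let $f>0$ and $\int_\Omega f=|\Omega|$. Then (1) is solved by a homeomorphism of $\overline\Omega$ with $u,u^{-1}\in\bigcap_{p<\infty}W^{1,p}$ if and only if $f,1/f\in\bigcap_{p<\infty}L^p$.

For densities bounded below, this answers the question in [FK] for $p=\infty$ and all large finite $p$, in every dimension. The range of exponents in Theorem 1 is optimal by [BK, Mc], and by [Su] there is no analogue for signed data. We do not treat small $r$ or determine the best $\gamma$.

### Method

The Jacobian of $(y,t)\mapsto(y,t+b(y,t))$ is $1+\partial_tb$. The difficulty is that a primitive in $t$ of a rough function has no regularity in $y$. We first apply a random horizontal shear that oscillates rapidly in $t$. The density then equals a smoothed density plus $\partial_tb$, with small error and small $\nabla_yb$ outside a small set. We repeat this on the exceptional set. The shears are all triangular in the same way, so their large derivatives add instead of multiplying.

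Parts of the scheme resemble two devices from the commutator paper of Hytönen, Li, Tao and Yang [HLTY]. The first is to smooth an operator at the cost of a commutator error bounded by a small parameter times a maximal function [HLTY, Lemma 2.3]. Its counterpart here is Lemma 4. The second is to decouple local pieces by independent random signs on a sparse family of cubes [HLTY, Section 3]. Here we use random phases on the Whitney cubes of geometrically shrinking sets. No theorem of [HLTY] is needed.

The Fourier estimate in Lemma 5 is a form of velocity averaging [GLPS]. We also use Lipschitz truncation [AF], iterated one-dimensional rearrangement [Mo], and composition over nested cubes as in [RY].

## 2. Conventions

Until Section 8, $\Omega=(0,1)^n$, and constants $C,c>0$ depend only on $n$. We write $x=(y,t)\in\mathbb R^{n-1}\times\mathbb R$ and $\nabla'=\nabla_y$. Functions are Borel, matrices carry the operator norm, and $M$ is the centred Hardy–Littlewood maximal operator. We put $u^*g=(g\circ u)\det Du$.

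For a bounded open set $U$, let $\mathcal G(U)$ be the set of homeomorphisms $u$ of $\mathbb R^n$ such that $u=\mathrm{id}$ off $U$, $u^{\pm1}\in W^{1,p}_{\rm loc}$ for all $p<\infty$, and $\det Du$ lies between two positive constants. We use the following standard facts.

**(F1)** Homeomorphisms in $W^{1,p}_{\rm loc}$, $p>n$, satisfy the change of variables formula. If $u^{\pm1},v^{\pm1}\in W^{1,p}_{\rm loc}$ with $p\ge2n$, then $(u\circ v)^{\pm1}\in W^{1,p/3}_{\rm loc}$ and the chain rule holds. This follows from smooth approximation and Hölder's inequality. In particular, $\mathcal G(U)$ is a group.

**(F2)** If $v\in\mathcal G(U)$ and $L^{-1}\le\det Dv\le L$, then $\|g\circ v\|_{L^p(U)}\le L^{1/p}\|g\|_{L^p(U)}$ and $|Dv^{-1}|\circ v\le L|Dv|^{n-1}$.

**(F3)** Suppose that $u_m\in\mathcal G(U)$ have Jacobians in a fixed interval $[L^{-1},L]$ and that $Du_m$ is bounded in each $L^p(U)$. Then a subsequence converges uniformly, and weakly in each $W^{1,p}(U)$, to some $u\in\mathcal G(U)$. The Jacobians converge weakly to $\det Du$.

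We also use that the gradients of two Sobolev maps agree a.e. on the set where the maps agree.

## 3. A random shear

Let $U\subset\Omega$ be open, let $d=\operatorname{dist}(\cdot,U^c)$, and let $0<\varepsilon\le\varepsilon_0(n)$, with $\varepsilon_0$ small. Take a Whitney decomposition of $U$ into cubes $Q$ of side $\ell_Q$ such that $d\approx\ell_Q$ on $3Q$. Each $3Q$ meets at most $C$ other cubes $3R$, all of comparable size.

Choose a smooth partition of unity $\chi_Q$ on $U$ with supports inside $2Q$. Choose smooth cutoffs $0\le\zeta_Q\le1$ supported inside $3Q$ and equal to one on $2Q$. Both families have gradients bounded by $C/\ell_Q$.

Let $\mathbb T=(\mathbb R/2\pi\mathbb Z)^{6(n-1)}$, with its uniform probability measure. Define $\Phi:\mathbb T\to\mathbb R^{n-1}$ by
$$\Phi_i(\theta)=\sum_{j=1}^6\sin\theta_{ij}.$$
Its coordinates are independent, with characteristic function $J_0(\xi)^6=O(|\xi|^{-3})$, where $J_0$ is the Bessel function. Hence $\Phi$ has a density $\kappa\in C^1_c(\mathbb R^{n-1})$.

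For independent uniform phases $\theta=(\theta_Q)_Q$ in $\mathbb T$, set
$$W(x,\theta)=\varepsilon\sum_Q\ell_Q\zeta_Q(x)\Phi(\theta_Q),\qquad Y_\theta(x)=(y+W(x,\theta),t),\qquad \sigma=\varepsilon^2\sum_Q\ell_Q\zeta_Q .$$
Define averaging operators
$$Pg(x)=\mathbb E\,g(Y_\theta(x)),\qquad Vg(x)=\int_0^1g(y,t+z\sigma(x))\,dz,\qquad A=A_{U,\varepsilon}=VP .$$
Thus $Ag$ is an average of functions $g\circ Z$, where the maps $Z$ are bi-Lipschitz and satisfy
$$|DZ-I|\le C\varepsilon,\qquad |Z-\mathrm{id}|\le C\varepsilon d. \tag{3}$$
In particular, $Ag=g$ off $U$.

**Lemma 4.**

(a) If $\rho\ge0$, then $A\rho\le C\varepsilon^{-n-1}\sup_{U^c}M\rho$ on $U$.

(b) If $|h|\le1$, then $|\nabla'Ph|\le C/(\varepsilon d)$ and $|\nabla Ah|\le C/(\varepsilon^2d)$ in $U$.

(c) If $b\in W^{1,2}(\mathbb R^n)$, then $Ab\in W^{1,2}(\mathbb R^n)$ and $|\nabla Ab-A\nabla b|\le C\varepsilon A|\nabla b|$.

*Proof.* Let $W^Q$ be $W$ with its $Q$-term omitted. For $x\in2Q$, integration in $\theta_Q$ gives
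$$Pg(x)=\mathbb E\int g(y',t)\,(\varepsilon\ell_Q)^{1-n}\kappa\Big(\frac{y'-y-W^Q(x,\theta)}{\varepsilon\ell_Q}\Big)\,dy' .$$
Also $Ag(x)=\sigma^{-1}\int_t^{t+\sigma}Pg(y,t')\,dt'$, where $\sigma\approx\varepsilon^2d$ and $|\nabla\sigma|\le C\varepsilon^2$. Differentiation gives (b).

The same formulas give $A\rho\le C\varepsilon^{-n-1}|Q|^{-1}\int_{2Q}\rho$ on $Q$. Since $2Q$ lies in a ball of radius $C\ell_Q$ centred in $U^c$, this proves (a). Part (c) follows from (3) and the chain rule. ∎

We measure errors on $U$ by the pointwise seminorm
$$[H,b]_U=|H-\partial_tb|+|\nabla'b|+|b|/d .$$

**Lemma 5.** Let $|h|\le1$ and $0<\eta\le1/2$. There are a bi-Lipschitz map $S(y,t)=(S'(y,t),t)$ in $\mathcal G(U)$, a function $b\in W^{1,2}(\mathbb R^n)$ and a function $\rho\ge0$, with $b=\rho=0$ off $U$, such that
$$|S-\mathrm{id}|\le C\varepsilon d,\qquad |D_yS'-I|\le C\varepsilon,\qquad |\partial_tS'|\le C\eta^{-7}, \tag{4}$$
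$$[h\circ S-Ah,\ b]_U\le C\varepsilon+\rho\quad\text{a.e. in }U, \tag{5}$$
$$\int\rho\le C\eta|U|,\qquad M\rho\le C\eta\ \text{ on }U^c. \tag{6}$$

*Proof.* Put $s=\varepsilon^{-1}\eta^{-7}$. Take independent uniform variables $\alpha_Q\in\mathbb T$ and $\beta_Q\in[0,1]^{6(n-1)}$, and define
$$\theta_Q(t)=\alpha_Q+s\beta_Qt/\ell_Q,\qquad S(x)=Y_{\theta(t)}(x).$$
By bounded overlap, $S$ is Lipschitz and satisfies (4) for all values of the parameters. On each horizontal plane it is a small Lipschitz perturbation of the identity, so $S$ is bi-Lipschitz. Write
$$h\circ S-Ah=\sum_QF_Q+(Ph-VPh),\qquad F_Q=\chi_Q\,(h\circ S-Ph). \tag{7}$$

*Step 1: a Fourier estimate.* Fix $Q$ and dilate so that $\ell_Q=1$. Let $(\xi,\tau)$ be the variables dual to $(y,t)$, and put
$$\Gamma=\{|\tau|\le(1+|\xi|)/\eta\},\qquad X_Q=\int_\Gamma|\widehat{F_Q}|^2 .$$
We claim that
$$\mathbb EX_Q\le C\eta^2. \tag{8}$$

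The function $G(x,\theta)=\chi_Q(x)h(Y_\theta(x))$ depends on at most $C$ of the phases $\theta_R$. Expand it in these phases as $G=\sum_kG_k(x)e^{ik\cdot\theta}$. Since $G_0=\chi_QPh$, for each $\beta$ we have, in $L^2(dx\,d\alpha)$,
$$F_Q=\sum_{k\ne0}G_k(x)e^{ik\cdot\alpha}e^{i\omega_kt},\qquad \omega_k=s\sum_Rk_R\cdot\beta_R/\ell_R .$$
The random variable $\omega_k$ has density at most $C/(s|k|)$. Orthogonality in $\alpha$, followed by averaging in $\beta$, gives
$$\mathbb EX_Q\le\sum_{k\ne0}\int|\widehat{G_k}(\xi,\tau)|^2\min\Big\{1,\frac{C(1+|\xi|)}{\eta s|k|}\Big\}\,d\xi\,d\tau. \tag{9}$$

Let $\vartheta_i=(\theta_Q)_{i1}$ for $1\le i\le n-1$. Choose a smooth function $0\le\psi(\vartheta)\le1$ supported where all $|\cos\vartheta_i|\ge\eta^2$, equal to one outside a set of measure $C\eta^2$, and with $|\nabla\psi|\le C\eta^{-2}$. Then $\|(1-\psi)G\|_2^2\le C\eta^2$.

If $h$ is smooth, then $\partial_{\vartheta_i}(h\circ Y_\theta)=\varepsilon\cos\vartheta_i\,(\partial_ih)\circ Y_\theta$ on $2Q$. Therefore
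$$\partial_{y_j}(\psi G)=\sum_i\partial_{\vartheta_i}\big(a_{ij}\,h\circ Y_\theta\big)+a_j\,h\circ Y_\theta, \tag{10}$$
where
$$a_{ij}=\frac{\psi\chi_Q(\delta_{ij}+\partial_{y_j}W_i)}{\varepsilon\cos\vartheta_i},\qquad a_j=\psi\,\partial_{y_j}\chi_Q-\sum_i\partial_{\vartheta_i}a_{ij}.$$
These coefficients are bounded by $C\varepsilon^{-1}\eta^{-4}$ and vanish for $x\notin2Q$. By approximation in $L^2_{\rm loc}$, (10) holds in distributions for every bounded $h$. Plancherel's theorem yields
$$\sum_k\int\frac{(1+|\xi|)^2}{(1+|k|)^2}\,\big|\widehat{(\psi G)_k}\big|^2\le C\varepsilon^{-2}\eta^{-8}.$$

Now split $G=(1-\psi)G+\psi G$ in (9). For the first part bound the minimum by $1$. For the second use its other entry, the Cauchy–Schwarz inequality, and $\|\psi G\|_2\le C$. We obtain
$$\mathbb EX_Q\le C\eta^2+\frac{C\varepsilon^{-1}\eta^{-4}}{\eta s}\le C\eta^2 .$$

*Step 2: one choice for all cubes.* There is $J=J(n)$ such that each $X_Q$ depends on at most $J$ pairs $(\alpha_R,\beta_R)$, and each pair affects at most $J$ of the $X_Q$. Enumerate the pairs and fix their values one at a time.

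By Markov's inequality, each value can be chosen so that none of the affected conditional expectations of the $X_Q$ grows by a factor larger than $2J$. Each $X_Q$ is affected at most $J$ times. We thus obtain parameters for which $X_Q\le C\eta^2$ for every $Q$.

*Step 3: the primitives.* Again normalize $\ell_Q=1$, and define a real function $B$ by
$$\widehat B=\mathbf 1_{\Gamma^c}\,\widehat{F_Q}/(i\tau).$$
Since $\|F_Q\|_2\le C$ and $X_Q\le C\eta^2$,
$$\|B\|_2+\|\nabla'B\|_2+\|F_Q-\partial_tB\|_2\le C\eta .$$
Put $b_Q=\zeta_QB$, and note that $\zeta_QF_Q=F_Q$. In the original scale, $\rho_Q=[F_Q,b_Q]_U$ is supported in $3Q$ and satisfies $\int\rho_Q\le C\eta|Q|$. Also $\|b_Q\|_{W^{1,2}}^2\le C|Q|$, so $\sum_Qb_Q$ converges in $W^{1,2}$.

Let $\rho=\sum_Q\rho_Q$. If a ball centred in $U^c$ meets $3Q$, then a fixed dilate of that ball contains $Q$. This gives (6).

For the last term of (7), put
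$$b^0(x)=-\int_0^1\int_t^{t+z\sigma(x)}Ph(y,t')\,dt'\,dz .$$
Then $|b^0|\le C\varepsilon^2d$ and $\partial_tb^0=Ph-VPh+O(\varepsilon^2)$. Lemma 4(b) gives $|\nabla'b^0|\le C\varepsilon$. So $b^0$ is Lipschitz and vanishes off $U$, and $b=b^0+\sum_Qb_Q$ satisfies (5). ∎

## 4. Iterating the shear

We now remove the remainder $\rho$. We keep the notation $U$, $d$, $\varepsilon$ and $A=A_{U,\varepsilon}$.

**Proposition 6.** Let $|h|\le1$. There are $\Psi\in\mathcal G(U)$ and a Lipschitz function $b$ vanishing off $U$ such that, a.e. in $U$,
$$[h\circ\Psi-Ah,\ b]_U\le C\varepsilon,\qquad |\det D\Psi-1|\le C\varepsilon .$$
Moreover, $\|D\Psi\|_{L^p(U)}\le(p/\varepsilon)^C|U|^{1/p}$ for all $1\le p<\infty$.

*Proof.* Put $\varepsilon_1=\varepsilon$ and $\varepsilon_m=\varepsilon^3/m^2$ for $m\ge2$. Put $\lambda_m=\varepsilon_{m+1}^{n+2}$ and $\eta_m=c\lambda_m$, with $c$ small.

Apply Lemma 5 in $U_1=U$ with parameters $\varepsilon_1,\eta_1$. This gives $S_1,b_1,\rho_1$. Set $H_1=h\circ S_1-Ah$. We construct decreasing open sets $U_m$ and functions $H_m,b_m,\rho_m$ such that $|H_m|\le2$, $\rho_m$ satisfies (6) for $U_m$ and $\eta_m$, and
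$$[H_m,b_m]_U\le a_m+\rho_m\ \text{ a.e. in }U,\qquad a_m=C_1\sum_{j\le m}\varepsilon_j. \tag{11}$$
Here $C_1=C_1(n)$, and $\varepsilon_0$ is so small that $a_m\le1$.

Given stage $m$, let
$$U_{m+1}=\{M\rho_m>\lambda_m\}.$$
For small $c$, (6) and the weak type inequality give $U_{m+1}\subset U_m$ and $|U_{m+1}|\le|U_m|/2$. Let $A'=A_{U_{m+1},\varepsilon_{m+1}}$. Then
$$A'\rho_m\le C\varepsilon_{m+1}\quad\text{a.e.}$$
On $U_{m+1}$ this is Lemma 4(a). Elsewhere it follows from Lebesgue differentiation.

By (11), $A'|\nabla b_m|+A'(|b_m|/d)\le C$ on $U$. By (3), the maps averaged in $A'$ change $d$ by a factor $1+O(\varepsilon_{m+1})$. Together with Lemma 4(c), this gives
$$[A'H_m,A'b_m]_U\le A'\big([H_m,b_m]_U\big)+C\varepsilon_{m+1}\le a_m+C\varepsilon_{m+1}. \tag{12}$$

Apply Lemma 5 to $H_m/2$ in $U_{m+1}$ with parameters $\varepsilon_{m+1},\eta_{m+1}$, and multiply the resulting functions by two. Call the output $S_{m+1},\tilde b,\rho_{m+1}$. If $U_{m+1}$ is empty, these are $\mathrm{id},0,0$. Set
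$$H_{m+1}=H_m\circ S_{m+1},\qquad b_{m+1}=A'b_m+\tilde b .$$
Since $\operatorname{dist}(\cdot,U_{m+1}^c)\le d$, adding (5) and (12) proves (11) at stage $m+1$.

Let $\Psi_m=S_1\circ\dots\circ S_m$. Then
$$H_m=h\circ\Psi_m-(Ah)\circ S_2\circ\dots\circ S_m .$$
The map $S_2\circ\dots\circ S_m$ moves $x$ by at most $C\varepsilon^3d(x)$. Lemma 4(b) and (11) therefore give
$$[h\circ\Psi_m-Ah,\ b_m]_U\le C\varepsilon+\rho_m. \tag{13}$$

Each $DS_j$ has the block form
$$\begin{pmatrix}I+O(\varepsilon_j)&O(\eta_j^{-7})\\0&1\end{pmatrix}.$$
Since $\sum_j\varepsilon_j\le C\varepsilon$, it follows that
$$|\det D\Psi_m-1|\le C\varepsilon,\qquad |D\Psi_m|\le C\sum_{j\le m}\eta_j^{-7}\le(m/\varepsilon)^C.$$
For $m\ge j$ we have $\Psi_m=\Psi_j$ off $U_{j+1}$. Hence
$$\int_U|D\Psi_m|^p\le\sum_{j\ge1}(j/\varepsilon)^{Cp}\,2^{1-j}|U|\le(p/\varepsilon)^{C'p}|U| .$$

By (F3), a subsequence converges to a map $\Psi\in\mathcal G(U)$ with the stated gradient and Jacobian bounds. For a.e. $x$ the sequence $\Psi_m(x)$ is eventually constant, so $h\circ\Psi_m\to h\circ\Psi$ in $L^1(U)$.

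Finally, $\rho_m\to0$ in $L^1$. By (13), $b_m$ and $\nabla b_m$ are uniformly integrable, so a subsequence converges weakly in $W^{1,1}$ to a function $b$ vanishing off $U$. By convexity, (13) passes to the limit. The limiting inequality also shows that $b$ is Lipschitz. ∎

**Proposition 7.** Let $K\ge2$, $K^{-1}\le f\le K$ and $\varepsilon\le cK^{-2}$. There is $v\in\mathcal G(U)$ such that, for all $1\le p<\infty$,
$$\Big|\frac{v^*(Af)}{f}-1\Big|\le CK^2\varepsilon\ \text{ a.e.},\qquad \|Dv\|_{L^p(U)}\le(p/\varepsilon)^C|U|^{1/p}.$$

*Proof.* Put $g=Af$, so that $K^{-1}\le g\le K$. Proposition 6, applied to $f/K$, gives $\Psi$ and $b$ with $[f\circ\Psi-g,b]_U\le CK\varepsilon$. Define $\varphi(y,t)=(y,T(y,t))$ by
$$\int_t^{T(y,t)}g(y,z)\,dz=b(y,t).$$
Then $|T-t|\le CK^2\varepsilon d\le d/2$. In $U$, differentiation gives
$$(g\circ\varphi)\,\partial_tT=g+\partial_tb=f\circ\Psi+O(K\varepsilon),$$
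$$(g\circ\varphi)\,\nabla'T=\nabla'b-\int_t^T\nabla'g\,dz .$$
Thus $(2K^2)^{-1}\le\partial_tT\le2K^2$, and $|\nabla'T|\le\varepsilon^{-C}$ by Lemma 4(b). So $\varphi\in\mathcal G(U)$ is $\varepsilon^{-C}$-bi-Lipschitz, and $\varphi^*g=f\circ\Psi+O(K\varepsilon)$.

For $v=\varphi\circ\Psi^{-1}$ we get $v^*g=(f+O(K\varepsilon))(1+O(\varepsilon))$. The gradient bound follows from (F2) and Proposition 6. ∎

## 5. Two lemmas at the boundary

Both lemmas use the following decomposition. Fix an integer $N\ge4n$, and put $\Omega_j=(N^{-j},1-N^{-j})^n$ for $j\ge1$. For $j\ge0$, let $\mathcal Q_j$ be the family of closed $N$-adic subcubes of $\overline\Omega$ of side $N^{-j}$ that meet $\partial\Omega$. The *children* of $Q\in\mathcal Q_j$ are the members of $\mathcal Q_{j+1}$ contained in $Q$. Their total volume is at most $2n|Q|/N$.

The boxes $T_Q=Q\cap\overline{\Omega_{j+1}}$, for $Q\in\mathcal Q_j$ and $j\geq0$, tile $\Omega$, and $|T_Q|\ge|Q|/2$. Normalize the functions $(1-N^{j+2}\operatorname{dist}(\cdot,T_Q))_+$ to obtain a partition of unity $\psi_Q$ on $\Omega$. It has bounded overlap, and
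$$\int\psi_Q\approx|Q|,\qquad |\nabla\psi_Q|\le CN^3/\ell_Q,$$
with constants independent of $N$.

Put
$$B_Q=\operatorname{int}(2Q)\cap\Omega_{j+3},\qquad B'_Q=\operatorname{int}(3Q)\cap\Omega_{j+4}.$$
The box $B_Q$ contains the supports of $\psi_Q$ and of $\psi_R$ for each child $R$. Sort the cubes by $j$ modulo $5$ and by position modulo $3$. This gives $5\cdot3^n$ *classes*, and within each class the boxes $B'_Q$ are disjoint.

For bounded $h$ with $\int_\Omega h=0$, define
$$h_Q=\frac{\int h\psi_Q}{\int\psi_Q},\qquad \tilde h_Q=\frac{\sum_{R\subset Q}\int h\psi_R}{\int\psi_Q},$$
where $R$ runs over $Q$ and all its descendants. Then $\tilde h_{\overline\Omega}=0$ and $|\tilde h_Q-h_Q|\le C\|h\|_\infty/N$. The functions
$$a_Q=(h-h_Q)\psi_Q,\qquad a'_Q=(h_Q-\tilde h_Q)\psi_Q+\sum_{R\text{ child of }Q}\tilde h_R\psi_R$$
are supported in $B_Q$, have integral zero, and are bounded by $C\|h\|_\infty$. They satisfy
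$$h=\sum_Q(a_Q+a'_Q). \tag{14}$$

**Lemma 8.** Suppose that $K\ge2$, $K^{-1}\le g\le K$, $\int_\Omega g=1$ and $|\nabla g|\le K/\operatorname{dist}(\cdot,\partial\Omega)$. Then $g$ is the Jacobian of a $K^C$-bi-Lipschitz map in $\mathcal G(\Omega)$.

*Proof.* First consider a box with sides comparable to one. Let $g_0,g_1$ be $L$-Lipschitz functions on it with values in $[L^{-1},L]$, where $L\ge2$. Assume that they have equal integrals and equal boundary values. We claim that $u^*g_1=g_0$ for an $L^C$-bi-Lipschitz map $u$ fixing the boundary.

If $g_0$ and $g_1$ have equal integrals on all lines parallel to one axis, monotone rearrangement on those lines proves the claim. In general, write $g_\nu=\min(g_0,g_1)+\phi_\nu$ for $\nu=0,1$. Let $\pi_j$ be the tent function of integral one on the $j$th side of the box, and put
$$\phi_\nu^{(i)}=\Big(\int\phi_\nu\,dx_{i+1}\cdots dx_n\Big)\prod_{j>i}\pi_j(x_j),\qquad 0\le i\le n .$$
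These functions are nonnegative and vanish on the boundary. The functions $\phi_\nu^{(i)}$ and $\phi_\nu^{(i-1)}$ have equal integrals on lines parallel to the $i$th axis. Also $\phi_\nu^{(n)}=\phi_\nu$ and $\phi_0^{(0)}=\phi_1^{(0)}$. So $2n$ rearrangements prove the claim.

Now use (14) for $h=g-1$, with $N$ comparable to a large multiple of $K^2$. Start from the density $1$. Add the functions $a'_Q$ one class at a time, and then add the $a_Q$ one class at a time. Every intermediate density has the form $\sum_Qc_Q\psi_Q$, where each $c_Q$ is one of
$$1,\qquad 1+h_Q-\tilde h_Q,\qquad 1+\tilde h_Q,\qquad 1+h_Q,\qquad g .$$
It therefore takes values in $[(2K)^{-1},2K]$ and is $K^C/\ell_Q$-Lipschitz on $B_Q$.

At each of these $10\cdot3^n$ steps, apply the rescaled claim in the disjoint boxes $B_Q$ of the class. The resulting maps, composed in order, prove the lemma. ∎

**Lemma 9.** Let $|h|\le1$, $h=0$ off $\Omega$, $\int h=0$, and $\Lambda\ge\Lambda_0(n)$. There is a $C\Lambda$-Lipschitz vector field $w$, vanishing off $\Omega$, such that $\rho=|\operatorname{div}w-h|$ satisfies
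$$\int\rho+\sup_{\Omega^c}M\rho\le Ce^{-c\Lambda}. \tag{15}$$

*Proof.* Use (14) with $N=4n$. Fix $Q$, rescale so that $\ell_Q=1$, and let $a=a_Q+a'_Q$.

Take a cutoff $\zeta\in C_c^\infty(B'_Q)$ equal to one near $\overline{B_Q}$. The divergence of $\zeta\nabla\Delta^{-1}a$ differs from $a$ by a function of integral zero and bounded $C^1$ norm. By iterated integration, this difference is the divergence of a field of bounded $C^1$ norm supported in a fixed compact subset of $B'_Q$. Subtracting it, we obtain a field $w_0$, supported in a fixed compact subset of $B'_Q$, with $\operatorname{div}w_0=a$. The Calderón–Zygmund inequality gives
$$\|Dw_0\|_q\le Cq\qquad(2\le q<\infty).$$

Let $E=\{M|Dw_0|>\Lambda\}$. Choosing $q$ to be a small multiple of $\Lambda$, we get $|E|\le(Cq/\Lambda)^q\le e^{-c\Lambda}$. For large $\Lambda_0$ we also have $E\subset B'_Q$. The standard inequality
$$|w_0(x)-w_0(x')|\le C|x-x'|\big(M|Dw_0|(x)+M|Dw_0|(x')\big)$$
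shows that $w_0$ is $C\Lambda$-Lipschitz on $E^c$. Let $w_Q$ be a $C\Lambda$-Lipschitz extension of this restriction. It vanishes off $B'_Q$, and in the original scale
$$\int|\operatorname{div}w_Q-a|\le C\Lambda e^{-c\Lambda}|Q| .$$

Put $w=\sum_Qw_Q$. If a ball centred off $\Omega$ meets $B'_Q$, then a fixed dilate of it contains $Q$. Since $|Q|\le2|T_Q|$ and the $T_Q$ tile $\Omega$, (15) follows after decreasing $c$. ∎

## 6. Proof of Theorem 1 on the cube

**Lemma 10.** There is $\delta_0=\delta_0(n)\in(0,1/4)$ with the following property. If $|f-1|\le\delta\le\delta_0$ and $\int_\Omega f=1$, then there are $v\in\mathcal G(\Omega)$ and $f'$ such that $v^*f'=f$, $|f'-1|\le\delta^{5/4}$, and
$$\|Dv-I\|_p\le\delta^{1/2}+(p/\delta)^C\exp(-\delta^{-1/5}/p)\qquad(1\le p<\infty). \tag{16}$$

*Proof.* Extend $f$ by one. Apply Lemma 9 to $(f-1)/\delta$ with $\Lambda=\delta^{-1/4}$, and put $\Theta=\mathrm{id}+\delta w$. Then $|D\Theta-I|\le C\delta^{3/4}$, so $\Theta\in\mathcal G(\Omega)$. With $\varepsilon=\delta^{3/2}$,
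$$|\det D\Theta-f|\le C\varepsilon+\delta\rho .$$
The density $g=(f/\det D\Theta)\circ\Theta^{-1}$ therefore satisfies
$$\tfrac12\le g\le2,\qquad |g-1|\le C\varepsilon+\tilde\rho,\qquad\text{where }\tilde\rho=\rho\circ\Theta^{-1}.$$
The function $\tilde\rho$ also satisfies (15), because $\Theta$ is $2$-bi-Lipschitz and fixes $\Omega^c$.

Let $U=\{M\tilde\rho>\varepsilon^{n+2}\}$. For small $\delta_0$, (15) gives $U\subset\Omega$ and $|U|\le\exp(-\delta^{-1/5})$. By Lemma 4(a) on $U$, and Lebesgue differentiation off $U$, we have $|A_{U,\varepsilon}g-1|\le C\varepsilon$ a.e.

Proposition 7 with $K=2$ now gives $\tilde v\in\mathcal G(U)$ with $\det D\tilde v=g\,(1+O(\varepsilon))$. Put
$$v=\tilde v\circ\Theta,\qquad f'=(f/\det Dv)\circ v^{-1}.$$
Then $|f'-1|\le C\varepsilon\le\delta^{5/4}$. Off $\Theta^{-1}(U)$ we have $Dv=D\Theta$ a.e. On that set we use the gradient bound of Proposition 7. This proves (16). ∎

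**Small oscillation.** Suppose that $|f-1|\le\delta_0$. Put $f_0=f$ and $\delta_k=\delta_0^{(5/4)^k}$. Lemma 10 gives $v_k$ and $f_{k+1}$ with $v_k^*f_{k+1}=f_k$ and $|f_k-1|\le\delta_k$. Each $f_k$ has integral one by change of variables.

Let $u_0=\mathrm{id}$ and $u_{k+1}=v_k\circ u_k$. Then $\det Du_k=f/(f_k\circ u_k)$ lies in $[1/2,2]$ and tends to $f$ in $L^\infty$.

Fix $p\ge2$ and put $p_k=2p(k+1)^2$, so that $\sum_k1/p_k\le1/p$. Hölder's inequality and (F2) give
$$\|Du_m\|_{L^p(\Omega)}\le\prod_{k\ge0}\big(1+2\|Dv_k-I\|_{p_k}\big).$$
If $p_k\le\delta_k^{-1/10}$, then by (16) the $k$th factor is at most
$$1+2\delta_k^{1/2}+\delta_k^{-C}\exp(-\delta_k^{-1/10}).$$
The product of these factors is at most $C$.

For every other $k$ we have $k\le C\log p$ and $p_k/\delta_k\le p^C$, so the $k$th factor is at most $p^C$. Hence $\|Du_m\|_{L^p(\Omega)}\le\exp(C\log^2p)$. By (F3) and (F2), a limit $u\in\mathcal G(\Omega)$ solves (1) and satisfies (2).

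**General $K$.** Apply Proposition 7 with $U=\Omega$ and $\varepsilon=cK^{-2}$. Choose $c$ so small that, with $g=Af$,
$$|v^*g/f-1|\le\delta_0/4 .$$
Then $\mu=\int_\Omega g=\int_\Omega v^*g$ satisfies $|\mu-1|\le\delta_0/4$. By Lemma 4(b) and Lemma 8, $g/\mu$ is the Jacobian of a $K^C$-bi-Lipschitz map $\varphi\in\mathcal G(\Omega)$.

The density
$$f'=\frac{f}{\det D(\varphi\circ v)}\circ(\varphi\circ v)^{-1}$$
has integral one and satisfies $|f'-1|\le\delta_0$. Let $u'$ be the solution for $f'$ constructed above. Then $u=u'\circ\varphi\circ v$ solves (1). Estimate (2) follows from (F2) and Hölder's inequality. ∎

## 7. Proof of Theorem 2 on the cube

Put $F=f+1/f$, $K_0=\max(2^n,\int_\Omega F)$ and $K_m=K_0^{2^m}$. Let $E_0=\Omega$, regarded as a single cube. For $m\ge1$, let $E_m$ be the union of the maximal open dyadic subcubes on which the average of $F$ exceeds $K_m$. On each such cube this average is at most $2^nK_m\le K_m^2$. By Jensen's inequality,
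$$|E_m|\le K_m^{-r}\|F\|_r^r\qquad(m\ge1). \tag{17}$$

Let $f_m$ equal $f$ off $E_m$, and equal the average of $f$ on each cube of $E_m$. Then $f_0=1$ and $f_m\to f$ a.e. Jensen's inequality and Lebesgue differentiation give $K_m^{-2}\le f_m\le K_m^2$. The ratio $f_{m+1}/f_m$ lies in $[K_m^{-6},K_m^6]$, equals one off $E_m$, and has mean one on each cube of $E_m$.

Apply Theorem 1 in each of these cubes and glue the maps, using (F3). We obtain $v_m\in\mathcal G(E_m)$, preserving each cube, with
$$\det Dv_m=f_{m+1}/f_m,\qquad \|Dv_m\|_{L^p(\Omega)}\le K_m^C\exp(C\log^2p).$$
Put $u_0=\mathrm{id}$ and $u_{m+1}=u_m\circ v_m$. Since $f_m\circ v_m=f_m$, induction gives $\det Du_m=f_m$.

We have $\prod_{i\le m}K_i\le K_m^2$, so every composition $v_i\circ\dots\circ v_m$ has Jacobian in $[K_m^{-12},K_m^{12}]$. Hölder's inequality with $m+1$ equal exponents, together with (F2), gives
$$\|Du_{m+1}\|_{L^{2p}(\Omega)}\le K_m^C\exp\big(C(m+1)\log^2(2p(m+1))\big)\le C_pK_m^{C+1}.$$
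The last step uses the doubly exponential growth of $K_m$. By (F2), a bound of the same form holds for the inverses. The powers of $K_m$ do not depend on $p$.

The maps $u_{m+1}$ and $u_m$ agree off $E_m$. Their inverses agree off $u_m(E_m)$, which has measure at most $K_m^2|E_m|$. By Hölder's inequality and (17),
$$\|Du_{m+1}-Du_m\|_p+\|Du_{m+1}^{-1}-Du_m^{-1}\|_p\le C(p,r,f)\,K_m^{C_2-r/(2p)},$$
where $C_2=C_2(n)$.

Take $\gamma=1/(2C_2+2)$ and $p=\gamma r>n$. The right side is summable. So $u_m$ and $u_m^{-1}$ converge in $W^{1,p}$, and hence uniformly. Their limits are mutually inverse homeomorphisms, and $u=\lim u_m$ solves (1). The construction does not depend on $r$. ∎

## 8. Lipschitz domains

Constants may now depend on $\Omega$. Write $\Omega=O_1\cup\dots\cup O_J$, where each open set $O_i$ is an orientation-preserving bi-Lipschitz image of the open cube. Since $\Omega$ is connected, we can order these sets so that
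$$O_i'=O_i\cap\bigcup_{j>i}O_j\ne\emptyset\qquad(i<J).$$

Call a change from a density $g_0$ to a density $g_1$ a *move* if they have equal integrals and differ only in one $O_i$. Pull both back to the cube and normalize them to have integral one. Let $u_0,u_1$ be the corresponding solutions on the cube. Transfer $u_1^{-1}\circ u_0$ to $O_i$ and extend it by the identity. The resulting map $u$ satisfies $u^*g_1=g_0$.

**Proof of Theorem 1.** Put $\nu=1/(2K)$ and start from $f$. For $i=1,\dots,J-1$ in turn, replace the current density on $O_i$ by $\nu+c_i\mathbf 1_{O_i'}$, where $c_i\ge0$ is chosen to preserve the integral. Then replace the density on $O_J$ by its average there.

All these densities lie in $[\nu,CK]$. The last one equals $\nu$ off $O_J$ and is constant on $O_J$, so it does not depend on $f$. In particular, the same procedure leads to it from the density $1$. Thus $2J$ moves connect $f$ to $1$. Composing the corresponding maps gives a solution of (1). Estimate (2) follows from the cube case, (F2) and Hölder's inequality. ∎

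**Proof of Theorem 2.** For $i=1,\dots,J$ in turn, replace the current density on $O_i$ by its average there. Each intermediate density and its reciprocal lie in $L^r$, so Section 7 applies to these moves. The final density takes finitely many positive values, so Theorem 1 applies to it.

We have composed a number of maps that depends only on $\Omega$. By (F1), the conclusion follows after decreasing $\gamma$ by a factor depending only on $\Omega$. ∎

**Proof of Corollary 3.** Sufficiency is Theorem 2. For necessity, note that $f\le|Du|^n$ and, by change of variables,
$$\int_\Omega f^{-p}=\int_\Omega(\det Du^{-1})^{p+1}\le\int_\Omega|Du^{-1}|^{n(p+1)}<\infty. \qquad ∎$$
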